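\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lcycle}{\textsc{Longest Cycle}}
\newcommand{\lpath}{\textsc{Longest Path}}
\newcommand{\cheap}{\textsc{Cheap Separation}}

\title{An approximation scheme for longest cycles in planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\lcycle{} asks for a simple directed cycle of maximum weight in a digraph with nonnegative arc weights. On general digraphs this problem, like its companion \lpath{}, is NP-hard to approximate within $n^{1-\eps}$, as shown by Bj\"orklund, Husfeldt, and Khanna~[ICALP 2004]. Their reduction breaks down on planar digraphs. Yet even there, the known methods guarantee only solutions of polylogarithmic length, also when quasi-polynomial time is allowed.

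We show that the hardness does not persist: in planar digraphs, \lcycle{} admits a deterministic $(1-\eps)$-approximation in time $n^{\Oh(\eps^{-1}\log^3 n)}$. The same holds for the longest path between two vertices of a common face. For unrestricted \lpath{} with unit weights we find a path of length $(1-\eps)\sqrt{\mathrm{OPT}}$. The idea is to wrap part of a separator in directed cycles that are greedily pushed as far as possible, alternately to the left and to the right. We prove that $\Oh(\log n)$ such cycles suffice to steer any solution away from that part without losing a single arc outside of them.
\end{abstract}

\section{Introduction}\label{sec:intro}

Few basic graph problems resist approximation as stubbornly as finding long paths and cycles in digraphs. In \lcycle{} the input is a digraph with nonnegative weights on the arcs, and we look for a simple directed cycle of maximum total weight; \lpath{} is defined analogously. Bj\"orklund, Husfeldt, and Khanna~\cite{BHK} proved that for every $\eps>0$, approximating either problem within $n^{1-\eps}$ is NP-hard, already for unit weights and Hamiltonian digraphs of bounded outdegree. Their reduction starts from \textsc{2-Disjoint Paths}, which is NP-hard in digraphs~\cite{FHW}.

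This makes planar digraphs a natural test case. There, \textsc{$k$-Disjoint Paths} can be solved in polynomial time for fixed $k$~\cite{Schrijver} and is fixed-parameter tractable~\cite{CMPP}, so the source of the hardness disappears. Finding an optimum remains NP-hard~\cite{GJT}. However, to the best of our knowledge, it has been open whether planarity permits a ratio as weak as $n^{0.99}$ for either problem. The available tools are parameterized algorithms. They find a directed path or cycle of length at least $k$ in time $2^{\Oh(k)}\cdot n^{\Oh(1)}$~\cite{AYZ,FLPS}, and a directed path on $k$ vertices in time $2^{\sqrt{k}\log^{\Oh(1)}k}\cdot n^{\Oh(1)}$ if the input is planar or excludes a minor~\cite{FLMPPS,MPP}. Even in quasi-polynomial time, these give solutions of only polylogarithmic length. Much longer cycles can be found in undirected graphs~\cite{ChenYu,Gabow}, but those methods traverse edges in both directions.

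We prove that planar digraphs behave very differently from general ones.

\begin{theorem}\label{thm:cycle}
Given an $n$-vertex planar digraph with nonnegative arc weights, an arc $e^\star$ that lies on a cycle, and $\eps\in(0,1)$, one can deterministically find in time $n^{\Oh(\eps^{-1}\log^3 n)}$ a cycle through $e^\star$ whose weight is at least $1-\eps$ times the maximum weight of a cycle through $e^\star$.
\end{theorem}

Trying all choices of $e^\star$ gives a quasi-polynomial-time approximation scheme for \lcycle{} in planar digraphs. In particular, the problem is not APX-hard on this class, unless all of NP can be solved in quasi-polynomial time. Under the same assumption, our second theorem shows that the $n^{1-\eps}$-hardness of \lpath{} does not extend to planar digraphs either.

\begin{theorem}\label{thm:path}
Given an $n$-vertex plane digraph and $\eps\in(0,1)$, one can deterministically find in time $n^{\Oh(\eps^{-1}\log^3 n)}$:
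\begin{enumerate}
\item[(i)] for nonnegative arc weights and two given vertices $s,t$ on a common face, an $s$-to-$t$ path of at least $1-\eps$ times the maximum weight, provided $t$ is reachable from $s$; and
\item[(ii)] a path of length at least $(1-\eps)\sqrt{L}$, where $L$ is the length of a longest path.
\end{enumerate}
\end{theorem}

Our approach has a parallel in the work of Hatzel, Majewski, Pilipczuk, and Soko{\l}owski~\cite{HMPS} on detours in planar digraphs. They delete breadth-first search layers to bring terminals onto one face, and then replace a path of the solution by the leftmost or rightmost one, which leaves the most room for the rest. We make a similar extremal choice for closed curves. Around a connected set we draw the tightest possible clockwise cycle, around it the tightest anti-clockwise cycle, and so on. Tightness means that one can get from each of these cycles to the next along a curve that any directed cycle crosses only $\Oh(1)$ times. So in every part of the graph, either separators are cheap to cross, or there are many nested cycles of alternating orientation. In the second case we show that $\Oh(\log n)$ of these cycles let a solution avoid everything inside them while keeping all its arcs outside. This yields balanced separators that a near-optimal cycle meets only polylogarithmically many times, and Theorem~\ref{thm:cycle} follows by dynamic programming. Theorem~\ref{thm:path} uses in addition the deletion argument of~\cite{HMPS}.

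Several further ingredients have predecessors. Extremal cycles belong to the lattice structure described by Khuller, Naor, and Klein~\cite{KNK}, and layering by alternating reachability is due to Thorup~\cite{Thorup}; we use it in the dual. Nested cycles of alternating orientation, and their duality with curves of few alternations, were used by Cygan et al.~\cite{CMPP} for an irrelevant vertex rule. There the number of cycles needed grows quickly with the number of terminals, whereas we have to preserve up to $n$ arcs. The results closest to our rerouting lemma concern \emph{undirected} cycles through prescribed terminals. Gahlawat, Rathod, and Zehavi~\cite{GRZ} showed that logarithmically many nested cycles suffice in planar graphs, and Bentert, Cavallaro, and Wiederrecht~\cite{BCW} proved a logarithmic bound in a more general setting. As in these works, we show that a deep intrusion of a minimal solution must branch exponentially. To respect arc directions we use the double-bridge exchange known from heuristics for the travelling salesman problem. The overall recursion combines the separators of Lipton and Tarjan~\cite{LT} with Baker's shifting~\cite{Baker}, in the spirit of the approximation schemes in~\cite{Arora,GKP}.

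Two questions remain open. Our running time is quasi-polynomial, and we do not know whether a polynomial-time scheme exists. Also, for paths with arbitrary endpoints we obtain only the square root of the optimum. Such a path may spiral around its origin, and then it crosses our separators too often.

\section{Preliminaries}\label{sec:prelim}

\paragraph*{Graphs.}
Paths and cycles in a digraph are simple and directed, and the length of a path is its number of arcs. Logarithms are binary. Weights are only added and compared, and we count each such operation as one step.

Let $G$ be the input of Theorem~\ref{thm:cycle} and let $w$ be its weight function. If $e^\star$ is a loop, there is nothing to do. Otherwise we delete loops, and from each set of parallel arcs we keep only one: $e^\star$ if it belongs to the set, and a heaviest arc otherwise. We then restrict $G$ to the block of the underlying multigraph that contains $e^\star$. From now on $G$ has $\Oh(n)$ arcs and is $2$-connected (possibly just two opposite arcs).

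\paragraph*{Plane embeddings.}
We fix an embedding of $G$ in the sphere. By $2$-connectivity, every face is a disc bounded by an undirected cycle, and every arc has a \emph{left face} and a different \emph{right face}. A set of faces is \emph{dual-connected} if it is connected in the undirected dual of $G$.

Let $H$ be the undirected graph whose \emph{nodes} are the vertices, arcs, and faces of $G$, two nodes being adjacent if they are incident in $G$. This is the barycentric subdivision of $G$, a simple triangulation of the sphere with $\Oh(n)$ nodes. We call a set of nodes connected if it induces a connected subgraph of $H$. A cycle of $G$ is identified with the set of its vertices and arcs, and for $X\subseteq V(H)$ we write $w(X)$ for the total weight of the arcs in $X$. We need two standard properties of triangulations.

\begin{fact}[\cite{LT}]\label{fact:lt}
Let $T$ be a spanning tree of $H$ and $Q\subseteq V(H)$. There is an edge $xy\notin E(T)$ such that each of the two open regions bounded by the cycle in $T+xy$ contains at most $\frac23|Q|$ nodes of $Q$.
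\end{fact}

\begin{fact}[see~\cite{MT}]\label{fact:sep}
If a set $\Lambda\subseteq V(H)\setminus\{o,x\}$ meets every path from $o$ to $x$ in $H$, then $H[\Lambda]$ contains a cycle that has $o$ and $x$ on different sides.
\end{fact}

\paragraph*{Dual paths and extremal cycles.}
Consider the digraph on the faces and arcs of $G$ in which, for every arc $e$, the left face of $e$ points to $e$, and $e$ points to its right face. A directed path in this digraph is a \emph{dual path}. Every dual path is also a path in $H$.

\begin{observation}\label{obs:once}
A cycle $C$ of $G$ contains at most one node of any dual path.
\end{observation}

\begin{proof}
A dual path can meet $C$ only in an arc of $C$, where it passes from the left side of $C$ to the right side. It can never return to the left side.
\end{proof}

The \emph{right closure} of a set $A$ of faces consists of the faces reachable from $A$ by dual paths, and the \emph{left closure} consists of the faces from which $A$ can be reached. A set equal to its right (left) closure is \emph{right-closed} (\emph{left-closed}).

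\begin{observation}\label{obs:extremal}
Let $A$ be a nonempty, dual-connected, right-closed set of faces, and let $O$ be a component of the dual of $G$ with $A$ removed. Then the arcs separating $O$ from the other faces form a directed cycle that has $O$ on its left. The same holds with left and right exchanged.
\end{observation}

\begin{proof}
Both $O$ and its complement are dual-connected, so these arcs form a cycle of the underlying multigraph. Each of them has one face in $O$ and the other in $A$. Since $A$ is right-closed, the face in $A$ is the right one.
\end{proof}

A cycle that has a set of faces on its right has the entire right closure of this set on its right. Thus Observation~\ref{obs:extremal} describes the tightest cycle of a given orientation around a set. It is the closed counterpart of a leftmost path.

\paragraph*{Links and distances.}
Let $Q\subseteq V(H)$. The \emph{holes} of $Q$ are the components of $H-Q$. A \emph{link} is the node set of an edge of $H$, of a dual path, or of a hole. Links are connected, and by Observation~\ref{obs:once},
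\begin{equation}\label{eq:link}
\text{for every cycle $C$ of $G$, every link contains at most two nodes of $C\cap Q$.}
\end{equation}
We write $\dist_Q(x,y)$ for the least $k$ for which there are nodes $x=x_0,x_1,\dots,x_k=y$ such that every two consecutive ones lie in a common link. This is a metric on $V(H)$, computable in polynomial time. Throughout the paper we set
\[
d=6\lfloor\log n\rfloor+7\qquad\text{and}\qquad r=3d+2 .
\]

\section{Longest Cycle}\label{sec:cycle}

This section is devoted to Theorem~\ref{thm:cycle}. We first reduce it to the following problem, in which $c$ is a sufficiently large absolute constant. Note that the list has to be produced without knowing the cycle $C$.

\begin{tcolorbox}
\noindent\cheap

\smallskip
\noindent\textbf{Input:} An integer $h$, a nonempty set $Q\subseteq V(H)$ with at most $h$ holes, and $\delta\in(0,1)$. Put $q=2h+1+\lceil 2/\delta\rceil$ and $\kappa=\lceil cq\log n\rceil$.

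\smallskip
\noindent\textbf{Task:} List at most $q^2$ partitions $(X,Q_1,Q_2)$ of $Q$ with the following properties.
\begin{enumerate}
\item[(a)] In each partition, no edge of $H$ joins $Q_1$ with $Q_2$. Each $Q_i$ has at most $\frac23|Q|$ nodes and at most four more holes than $Q$.
\item[(b)] For every cycle $C$ through $e^\star$ there are a listed partition and a cycle $C'$ through $e^\star$ such that
\[
C'\setminus Q=C\setminus Q,\qquad w(C'\cap Q)\geq(1-\delta)\,w(C\cap Q),\qquad |C'\cap X|\leq\kappa .
\]
\end{enumerate}
\end{tcolorbox}

\begin{lemma}\label{lem:separation}
\cheap{} can be solved in time polynomial in $n$ and $q$.
\end{lemma}

\paragraph*{The recursion.}
Let us see why Lemma~\ref{lem:separation} implies the theorem. Let $D=\Oh(\log n)$ be the least integer with $(2/3)^D|V(H)|<1$, and set $h=4D$ and $\delta=\eps/D$. Then $q=\Oh(\eps^{-1}\log n)$ and $\kappa=\Oh(\eps^{-1}\log^2n)$.

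We build a recursion tree of node sets, called \emph{regions}. The root is $V(H)$. The children of a nonempty region are the sets $Q_1$ and $Q_2$ of all partitions that Lemma~\ref{lem:separation} lists for it. By (a), a region at depth $i$ has at most $4i$ holes, and regions at depth $D$ are empty. The tree has $\Oh((2q^2)^D)$ regions.

We say that a set $Y$ of nodes is \emph{tame} in a region $Q$ if either $Q=\emptyset$, or there is a partition $(X,Q_1,Q_2)$ listed for $Q$ such that $|Y\cap X|\leq\kappa$ and $Y$ is tame in both $Q_1$ and $Q_2$. This property depends only on $Y\cap Q$.

\begin{claim}\label{cl:tame}
Let $Q$ be a region at depth $i$ and $C$ be a cycle through $e^\star$. There is a cycle $C^\star$ through $e^\star$ that is tame in $Q$ and satisfies $C^\star\setminus Q=C\setminus Q$ and $w(C^\star\cap Q)\geq(1-\delta)^{D-i}\,w(C\cap Q)$.
\end{claim}

\begin{proof}
We use induction from the leaves, where $Q=\emptyset$ and we take $C^\star=C$. For nonempty $Q$, take the partition and the cycle $C'$ provided by (b). Apply the induction hypothesis to $C'$ in $Q_1$, and then to the resulting cycle in $Q_2$. Neither application changes the cycle outside the respective region. So the final cycle meets $X$ in at most $\kappa$ nodes and is tame in both $Q_1$ and $Q_2$. Its weight in $Q$ is at least $(1-\delta)^{D-i-1}\,w(C'\cap Q)$.
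\end{proof}

Since $(1-\delta)^D\geq1-\eps$, it suffices to optimize over the cycles that are tame in the root.

\begin{claim}\label{cl:dp}
A heaviest cycle through $e^\star$ that is tame in $V(H)$ can be found in time $n^{\Oh(\kappa D)}$.
\end{claim}

\begin{proof}
Let $G'$ be obtained from $G$ by subdividing every arc, so that the vertices of $G'$ are the vertices and arcs of $G$. Cycles through $e^\star$ correspond to paths in $G'$ from the head of $e^\star$ to $e^\star$. A \emph{linkage} in $Q$ is a set of disjoint paths of $G'$ contained in $Q$. Its \emph{pattern} is the set of pairs (first node, last node) of these paths.

For every region $Q$ at depth $i$ and every pattern $\pi$ with at most $1+i\kappa$ pairs, we store a heaviest linkage in $Q$ that has pattern $\pi$ and is tame in $Q$, if there is one. For $Q=\emptyset$ this is trivial. Otherwise we enumerate
\begin{itemize}
\item a listed partition $(X,Q_1,Q_2)$ and a set $X'\subseteq X$ of size at most $\kappa$;
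\item one stored linkage for $Q_1$ and one for $Q_2$; and
\item a set of at most $2\kappa$ arcs of $G'$ incident with $X'$.
\end{itemize}
Among the unions of these objects, we keep a heaviest one that is a linkage in $Q$ with pattern $\pi$ and has no nodes in $X\setminus X'$, or in $Q_1\cup Q_2$ outside the two stored linkages. Such a union is tame in $Q$.

Conversely, consider any linkage with pattern $\pi$ that is tame in $Q$, and a partition witnessing this. Deleting its at most $\kappa$ nodes in $X$ leaves at most $1+(i+1)\kappa$ paths. By (a) they form a linkage in $Q_1$ and a linkage in $Q_2$, both tame. Replacing these by the stored linkages with the same patterns preserves disjointness and the pattern $\pi$, and does not decrease the weight. Hence the table is correct. The number of regions, patterns, and enumerated choices is $n^{\Oh(\kappa D)}$.
\end{proof}

As $\kappa D=\Oh(\eps^{-1}\log^3n)$, Theorem~\ref{thm:cycle} follows from Claims~\ref{cl:tame} and~\ref{cl:dp}. We are left with Lemma~\ref{lem:separation}, for which we need a way of rerouting cycles.

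\paragraph*{Rerouting along alternating cycles.}
The next lemma is the combinatorial core of the paper.

\begin{lemma}\label{lem:rings}
Let $Z_1,\dots,Z_d$ be vertex-disjoint cycles of $G$ bounding closed discs $\Delta_1\supset\dots\supset\Delta_d$, where $\Delta_i$ lies alternately on the left and on the right of $Z_i$. For every cycle $C$ not contained in $\Delta_1$, there is a cycle that coincides with $C$ outside $\Delta_1$ and is disjoint from $\Delta_d$.
\end{lemma}

\begin{proof}
Call $Z_1,\dots,Z_d$ the \emph{rings}. Among all cycles that coincide with $C$ outside $\Delta_1$, choose one with the fewest arcs not lying on rings, and call it $C$ again. We show that it avoids $\Delta_d$.

Enlarge $\Delta_1$ slightly to a closed disc $\Delta$ that contains no further vertices and meets every arc drawn outside $\Delta_1$ only in short pieces at its ends on $Z_1$. The components of $C\cap\Delta$ are called \emph{chords}. They are disjoint oriented curves with ends on $\partial\Delta$. Each contains a vertex, so there are at most $n$ of them. The \emph{height} of a chord is the largest $i$ such that it meets $Z_i$. A chord of height $i$ meets each of $Z_1,\dots,Z_{i-1}$ in at least two vertices.

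The chords cut $\Delta$ into discs, called \emph{cells}. With cells as vertices and chords as edges, we obtain a tree. A cell lies on one side of $C$, so all chords on its boundary are oriented the same way along this boundary. A \emph{segment} in a cell $R$ is a subpath of a ring that has at least one arc, has both ends on chords, and otherwise runs in the interior of $R$.

\begin{claim}\label{cl:forward}
No segment leads from a vertex $u$ of a chord to a later vertex $v$ of the same chord.
\end{claim}

\begin{proof}
The subpath of $C$ from $u$ to $v$ contains an arc that is on no ring, for otherwise it would follow the ring through $u$ and be equal to the segment. Replacing this subpath by the segment contradicts the choice of $C$.
\end{proof}

\begin{claim}\label{cl:ladder}
Let $b$ be a chord on the boundary of a cell $R$, let $x$ be an end of $b$, and let $p$ be a vertex of $b$ on $Z_j$. Then there are segments $\sigma_1,\dots,\sigma_{j-2}$ in $R$, with $\sigma_\ell\subseteq Z_\ell$, each of which has one end on $b$ strictly between $x$ and $p$ and the other end on a different chord. Going along $b$ from $x$ to $p$, we encounter them in the order of their indices, and they alternately leave and enter $b$.
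\end{claim}

\begin{proof}
Let $\ell<j$ and let $y$ be a point of $R$ in the interior of $\Delta_\ell$ that lies on $b$ or on another ring. A curve from $x$ to $y$ in $R$ enters $\Delta_\ell$ one more time than it leaves it. Each segment of $Z_\ell$ cuts the disc $R$ in two, and a segment that does not separate $x$ from $y$ is crossed equally often in both directions. So some segment of $Z_\ell$ separates $x$ from $y$ in $R$, with $\Delta_\ell$ on the side facing $y$.

Apply this with $\ell=j-1$ and $y=p$ to obtain $\sigma_{j-1}$. Then, for $\ell=j-2,\dots,1$, apply it with $y$ an interior point of $\sigma_{\ell+1}$ to obtain $\sigma_\ell$. The segments $\sigma_1,\dots,\sigma_{j-1}$ are disjoint and separate $x$ from $p$, in this order. Hence each has one end on $b$ between $x$ and $p$, and the other end on the complementary part of the boundary of $R$. As the orientations of the rings alternate, these segments alternately start and end on the part of $b$ between $x$ and $p$.

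Suppose that both ends of $\sigma_\ell$ lie on $b$ for some $\ell\leq j-2$. Since $\sigma_{\ell+1}$ lies between $\sigma_\ell$ and $p$, both its ends lie on $b$ as well. These two segments join the two parts of $b-p$ in opposite directions, so one of them contradicts Claim~\ref{cl:forward}.
\end{proof}

\begin{claim}\label{cl:branch}
If a chord $b$ has height at least $i+4$, where $i\geq1$, then one of the two cells at $b$ has at least three chords of height at least $i$ on its boundary.
\end{claim}

\begin{proof}
Let $R'$ and $R''$ be the cells at $b$, and let $p$ be a vertex of $b$ on $Z_{i+4}$. Suppose the claim fails. By Claim~\ref{cl:ladder}, each of $R'$ and $R''$ then has exactly one chord of height at least $i$ besides $b$. Call these chords $b'$ and $b''$, respectively. They are distinct, because the cells and chords form a tree.

Fix either of the two parts of $b-p$. Claim~\ref{cl:ladder} gives three segments $\sigma_i,\sigma_{i+1},\sigma_{i+2}$ in $R'$ that join this part with $b'$ and alternate in direction. So we can pick two of them such that one leaves $b$ at a vertex $u$ and the other enters $b$ at a later vertex $v$. Let the first one end at $v'\in b'$ and the second one start at $u'\in b'$. The segments are disjoint, and $b$ and $b'$ are oriented the same way along the boundary of $R'$. Therefore $u'$ precedes $v'$ on $b'$. We have obtained a \emph{switch}: two subpaths of $C$, from $u$ to $v$ and from $u'$ to $v'$, together with two disjoint segments leading from the first vertex of each subpath to the last vertex of the other. Each of the two subpaths joins different rings, so it contains an arc that is on no ring.

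Thus there is a switch in $R'$ on either side of $p$, and the same holds for $R''$. By symmetry, assume that $C$ visits $b,b',b''$ in this cyclic order. Take a switch in $R'$ before $p$ and a switch in $R''$ after $p$. Their four subpaths are disjoint. Denote them by $J_1,J_2,J_3,J_4$ in their order along $C$, so that $J_1,J_2\subseteq b$, $J_3\subseteq b'$, and $J_4\subseteq b''$. The first switch consists of $J_1,J_3$ and the second of $J_2,J_4$.

Remove the arcs and inner vertices of $J_1,\dots,J_4$ from $C$ and add the four segments, which are pairwise disjoint and meet $C$ only at their ends. Let $P_k$ be the remaining part of $C$ between $J_k$ and $J_{k+1}$, with indices modulo $4$. It ends at the first vertex of $J_{k+1}$. From there a segment leads to the last vertex of $J_{k+3}$, where $P_{k+3}$ begins. So we obtain a single cycle, which traverses $P_1,P_4,P_3,P_2$ in this order. It coincides with $C$ outside $\Delta_1$ and has fewer arcs not lying on rings, a contradiction.
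\end{proof}

We now prove by induction on $k$ that if a chord $b$ has height at least $6k+1$, then each of the two sides of $b$ in the tree contains at least $2^k$ chords, counting $b$ itself. This is clear for $k=0$. Let $k\geq1$ and $i=6k-5$, and let $R$ be the cell at $b$ on the side under consideration. As $b$ meets $Z_{i+6}$, Claim~\ref{cl:ladder} gives another chord of $R$ with height at least $i+4$. By Claim~\ref{cl:branch}, one of the two cells at that chord has three chords of height at least $i$. This cell lies on the considered side of $b$, and at least two of the three chords lead away from $b$ in the tree. Their sides facing away from $b$ are disjoint, and by induction each contains at least $2^{k-1}$ chords. This completes the induction.

If $C$ met $\Delta_d$, then some chord would have height $d=6(\lfloor\log n\rfloor+1)+1$, and there would be more than $n$ chords. This is impossible.
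\end{proof}

The greedy construction of extremal cycles shows that rings are available whenever two sets are far apart.

\begin{lemma}\label{lem:clear}
Let $Q\subseteq V(H)$, and let $K,W\subseteq V(H)$ be nonempty connected sets with $\dist_Q(K,W)>r$. For every cycle $C$ that meets $W$, there is a cycle $C'$ with $C'\cap W=C\cap W$ and $C'\cap K=\emptyset$.
\end{lemma}

\begin{proof}
Let $A_0$ be the set of faces that belong to $K$ or are adjacent in $H$ to a node of $K$. It is dual-connected, since $K$ is connected and the faces around any vertex are dual-connected. For $i=1,\dots,d$, obtain $A_i$ from $A_{i-1}$ in two steps. First add every face that shares a vertex with a face of $A_{i-1}$. Then take the right closure if $i$ is odd, and the left closure if $i$ is even. Every $A_i$ is dual-connected, and its faces are at distance at most $3i+1$ from $K$. Consequently, no node of $W$ is equal or incident to a face of $A_d$.

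Pick a face $f$ that is equal or incident to a node of $W$. Let $O_i$ be the component containing $f$ of the dual of $G$ with $A_i$ removed. By Observation~\ref{obs:extremal}, $O_i$ is bounded by a cycle $Z_i$, and it lies alternately on the left and on the right of $Z_i$. We have $O_1\supseteq\dots\supseteq O_d$. All faces at a vertex of $Z_{i-1}$ belong to $A_i$, so the cycles $Z_i$ are vertex-disjoint.

Consider the closed discs bounded by $Z_1,\dots,Z_d$ that do not contain $f$. The smallest of them contains all faces of $A_0$, and hence $K$. The set $W$ is connected and disjoint from $Z_d$, so it lies on the same side as $f$, outside the largest disc. It remains to apply Lemma~\ref{lem:rings} to $Z_d,\dots,Z_1$.
\end{proof}

\paragraph*{Constructing the separators.}
We are now ready to solve \cheap.

\begin{proof}[Proof of Lemma~\ref{lem:separation}]
All links and distances refer to the given set $Q$. Fix any node $o$, and define the \emph{level} of a node $z$ as $\lambda(z)=\dist_Q(o,z)$. The levels of nodes in one link differ by at most one.

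\begin{claim}\label{cl:tree}
We can compute a spanning tree $T$ of $H$ such that on every path of $T$ starting at $o$, the levels are nondecreasing and the nodes of any one level are covered by four links.
\end{claim}

\begin{proof}
Suppose that all nodes of level less than $i$ are already in $T$, and call them \emph{old}. A node of level $i$ shares a link with an old node, so it has at least one of four types:
\begin{enumerate}
\item it is reachable from an old node by a dual path;
\item it can reach an old node by a dual path;
\item it lies in a hole that contains an old node;
\item it is adjacent to an old node.
\end{enumerate}
We handle the types in this order. For each type, we attach its remaining nodes by a search forest that grows from the current tree and is restricted to nodes of that type. The search runs, respectively, forward along dual paths, backward along dual paths, inside holes, or along single edges from old nodes. It reaches all nodes of the type, because the path witnessing the type of a node uses only old nodes and nodes of the same type. Every root-to-leaf path of such a forest lies in one link. A path of $T$ starting at $o$ passes through each of the four forests at most once.
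\end{proof}

Let $xy$ be the edge given by Fact~\ref{fact:lt} for $T$ and $Q$, and let $P_x$ and $P_y$ be the paths of $T$ from $o$ to $x$ and to $y$. Call a set of nodes \emph{light} if it contains at most $\frac23|Q|$ nodes of $Q$. Every component of $H-(P_x\cup P_y)$ is light. These two paths may pass through too many levels, so we will truncate them with closed curves.

For $0\leq i\leq\lambda(x)$, let $M_i$ be the component containing $x$ of the subgraph of $H$ induced by the nodes of level at least $i$. For $i>\lambda(x)$ put $M_i=\emptyset$. Then $V(H)=M_0\supseteq M_1\supseteq\cdots$. For $1\leq i\leq\lambda(x)$, the set $V(H)\setminus M_i$ is connected and contains $o$. Indeed, $T$ connects the nodes of level less than $i$, and every other component of the higher levels has a neighbour among them.

Put $\tau=2r+1$. For $1\leq a\leq\lambda(x)-\tau$ we define the \emph{band}
\[
B_a=M_a\setminus M_{a+\tau}.
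\]

\begin{claim}\label{cl:band}
For every band $B_a$ we can compute a connected set $\Gamma_a\subseteq B_a$ and a subset $K_a\subseteq\Gamma_a$ such that
\begin{enumerate}
\item[(i)] $\Gamma_a$ meets every path of $H$ from $V(H)\setminus M_a$ to $M_{a+\tau}$;
\item[(ii)] $\Gamma_a\setminus K_a$ is covered by $\Oh(r)$ links; and
\item[(iii)] for every cycle $C$ of $G$ not contained in $B_a$, there is a cycle $C'$ with $C'\setminus B_a=C\setminus B_a$ and $C'\cap K_a=\emptyset$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $m=a+r$. The neighbours of $M_{m+1}$ outside this set have level $m$, lie in $M_m$, and separate $o$ from $x$. By Fact~\ref{fact:sep}, they contain a cycle $Z$ of $H$ with $o$ and $x$ on different sides. A chain of at most $r$ links starting on $Z$ is connected and has all its levels between $a$ and $a+2r$. Thus
\begin{equation}\label{eq:ball}
\text{every such chain is contained in $B_a$.}
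\end{equation}

Fix a node $z_0\in Z\cap P_x$. Call a node $z\in Z$ \emph{near} if $\dist_Q(z,P_x)\leq r$; in particular $z_0$ is near. For each near node $z$, fix a walk $S_z$ in $H$ that goes from $z$ to $P_x$ within at most $r$ links and then follows $P_x$ to $z_0$. The part on $P_x$ spans at most $r+1$ levels, all between $a$ and $a+2r$. So $S_z$ lies in $B_a$, and by Claim~\ref{cl:tree} it is covered by $\Oh(r)$ links.

Fix a curve from $o$ to $x$ in the sphere that avoids all other nodes and crosses edges of $H$ transversally. Call a closed walk in $B_a$ \emph{odd} if it crosses this curve an odd number of times. The cycle $Z$ is odd, and every odd closed walk meets every path from $o$ to $x$ in $H$.

The near nodes cut $Z$ into subpaths; if there is only one near node, the only piece is $Z$ itself. Close the piece between $z$ and $z'$ into a walk using $S_z$ and $S_{z'}$. Over all pieces, each $S_z$ is used twice and each edge of $Z$ once. Hence one of these closed walks is odd. Let $\Gamma_a$ be its node set, and let $K_a$ consist of the inner nodes of the corresponding piece of $Z$.

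Property (ii) is immediate. Property (i) holds because $V(H)\setminus M_a$ and $M_{a+\tau}$ are connected, avoid $\Gamma_a$, and contain $o$ and $x$, respectively. For (iii) we may assume that $K_a\neq\emptyset$. The set $K_a$ is connected, and so is
\[
W=(V(H)\setminus M_a)\cup P_x\cup M_{a+\tau}.
\]
No node of $K_a$ is near, so by~\eqref{eq:ball} we have $\dist_Q(K_a,W)>r$. Since $W\supseteq V(H)\setminus B_a$, property (iii) follows from Lemma~\ref{lem:clear}.
\end{proof}

Let $j$ be the largest index for which $M_j$ is not light. It exists, because $M_0$ is not light. We define two families of bands.
\begin{itemize}
\item If $j-q\tau\geq1$, the \emph{outer bands} are $B_{j-k\tau}$ for $k=1,\dots,q$.
\item If $j+1+q\tau\leq\lambda(x)$, the \emph{inner bands} are $B_{j+1+k\tau}$ for $k=0,\dots,q-1$.
\end{itemize}
If the respective condition fails, the family is empty. All these bands are pairwise disjoint. Let $Y$ be the set of nodes of $P_x\cup P_y$ whose level lies between $j-q\tau$ and $j+1+q\tau$. For each way of choosing one band from each nonempty family, let $S$ be the union of $Y$ and the sets $\Gamma_a$ of the chosen bands. There are at most $q^2$ choices. The set $S$ is nonempty, since $P_x$ has a node of level $j$, and it induces at most four components.

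\begin{claim}\label{cl:light}
Every component $U$ of $H-S$ is light.
\end{claim}

\begin{proof}
We may assume that $U$ contains a node $z\in(P_x\cup P_y)\setminus Y$, for otherwise $U$ lies in a component of $H-(P_x\cup P_y)$.

Suppose $\lambda(z)<j-q\tau$. Then an outer band $B_a$ was chosen, and $z\notin M_a$. By Claim~\ref{cl:band}(i), $U$ is disjoint from $M_{a+\tau}\supseteq M_j$. As $M_j$ is not light, $U$ is light.

Suppose $\lambda(z)>j+1+q\tau$. Since $x$ and $y$ are adjacent, we have $\lambda(x)\geq j+1+q\tau$, so an inner band $B_a$ was chosen. Following $P_x$ from $z$ to $x$, or $P_y$ and then the edge $yx$, shows that $z\in M_{j+1+q\tau}\subseteq M_{a+\tau}$. By Claim~\ref{cl:band}(i), $U\subseteq M_a\subseteq M_{j+1}$, and $M_{j+1}$ is light.
\end{proof}

We group the components of $H-S$ into two light sets $U_1$ and $U_2$. If some component has at least $\frac13|Q|$ nodes of $Q$, it alone forms $U_1$. Otherwise we add components to $U_1$ until it has at least $\frac13|Q|$ nodes of $Q$ or none are left. We list the partition
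\[
X=S\cap Q,\qquad Q_1=U_1\cap Q,\qquad Q_2=U_2\cap Q .
\]
The complement of $Q_1$ is the union of the holes of $Q$, the set $S$, and $U_2$, and every component of $U_2$ has a neighbour in $S$. So $Q_1$ has at most four more holes than $Q$, and the same is true of $Q_2$. This proves (a). All steps take time polynomial in $n$ and $q$.

To prove (b), let $C$ be a cycle through $e^\star$. A hole cannot meet two bands $B_a$ and $B_{a'}$ with $a'\geq a+2\tau$. Indeed, being connected, it would then contain a node of level $a+\tau-1$ and a node of level at least $a+2\tau$, while it is a single link. So in each nonempty family, at most $2h$ bands meet a hole, and at most one band contains $e^\star$. At least $2/\delta$ bands remain, and they are disjoint subsets of $Q$. Choose among them a band $B_a$ with
\[
w(C\cap B_a)\leq\tfrac{\delta}{2}\,w(C\cap Q).
\]

Apply Claim~\ref{cl:band}(iii) to the at most two chosen bands, one after the other. This is possible because $e^\star$ lies outside both bands and stays on the cycle. As the bands are disjoint, the resulting cycle $C'$ avoids the sets $K_a$ of both, and it agrees with $C$ outside the two bands. In particular $e^\star\in C'$, $C'\setminus Q=C\setminus Q$, and $w(C'\cap Q)\geq(1-\delta)\,w(C\cap Q)$.

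Finally, $Y$ is covered by $\Oh(q\tau)$ links by Claim~\ref{cl:tree}, and each $\Gamma_a\setminus K_a$ is covered by $\Oh(r)$ links. By~\eqref{eq:link} we get $|C'\cap X|=\Oh(q\log n)$, which is at most $\kappa$ for a suitable constant $c$.
\end{proof}

\section{Longest Path}\label{sec:path}

We now derive Theorem~\ref{thm:path} from Theorem~\ref{thm:cycle}. Here $G$ denotes the given plane digraph, without any of the preprocessing of Section~\ref{sec:prelim}.

For part (i), we may assume that $s\neq t$. Add an arc $e^\star$ of weight $0$ from $t$ to $s$, drawn in a face that contains both vertices. The digraph stays planar, and the cycles through $e^\star$ correspond to the $s$-to-$t$ paths of the same weight. So Theorem~\ref{thm:cycle} applies.

For part (ii), give all arcs weight $1$ and assume that $L\geq1$. For every pair of distinct vertices $s,t$ such that $t$ is reachable from $s$, compute a shortest $s$-to-$t$ path $S$. For all distinct vertices $u,v$ of $S$, let
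\[
G_{S,u,v}=G-(V(S)\setminus\{u,v\}).
\]
As in~\cite{HMPS}, deleting a connected set brings its neighbours onto one face. Here, a curve drawn alongside the part of $S$ between $u$ and $v$ shows that $u$ and $v$ lie on a common face of $G_{S,u,v}$. Hence, whenever $v$ is reachable from $u$ in this digraph, we can use part (i) to approximate a longest $u$-to-$v$ path in it. We output the longest of all the paths computed, including the shortest paths $S$. This takes $\Oh(n^4)$ applications of part (i).

\begin{claim}
The returned path has length at least $(1-\eps)\sqrt L$.
\end{claim}

\begin{proof}
Let $P$ be a longest path of $G$, leading from $s$ to $t$, and let $\ell$ be the length of the shortest path $S$ computed for this pair. If $\ell\geq\sqrt L$, then $S$ itself is long enough. Otherwise, note that $S$ has $\ell+1$ vertices, including both ends of $P$. They cut $P$ into at most $\ell$ subpaths, each with its ends on $S$ and no inner vertex on $S$. One of these subpaths has length at least $L/\ell>\sqrt L$. If it leads from $u$ to $v$, then it is a path of $G_{S,u,v}$. So the path found in this digraph has length at least $(1-\eps)\sqrt L$.
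\end{proof}

This completes the proof of Theorem~\ref{thm:path}.

\end{document}
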